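\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[colorlinks,citecolor=blue,linkcolor=black]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\mI}{\mathcal{I}}
\newcommand{\mJ}{\mathcal{J}}
\newcommand{\mQ}{\mathcal{Q}}
\newcommand{\mZ}{\mathcal{Z}}
\newcommand{\SP}{\operatorname{SP}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\E}[2]{\mathbb{E}[#1\mid #2]}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\hat}{\widehat}

\title[Pairwise sums and products in fields]{Infinite sets with monochromatic pairwise sums and products in fields}
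\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 05D10; Secondary: 11B30, 37A15}

\begin{document}

\begin{abstract}
Hindman constructed a finite coloring of $\N$ under which no infinite set has monochromatic pairwise sums and products. Whether a field can behave differently has remained open. We show that every $2$-coloring of $\Q$ admits an infinite set $B$ for which
\[
\{b+c,\ bc : b,c\in B,\ b\ne c\}
\]
is monochromatic, and that every additively syndetic subset of $\Q$ contains such a configuration. Over every infinite algebraic extension of a finite field, we obtain the conclusion for any finite number of colors. Over $\R$, we obtain it for any finite number of colors after a dilation. The problem for three or more colors over $\Q$ is left open.

The proofs adapt Ackelsberg's method for infinite polynomial patterns in $\Q$ to the affine group of a field. The main new tools are a structure theorem for the correlations $b\mapsto\int v(x)f(x+b)g(bx)\,d\mu$ and a Wiener--Wintner-type theorem with variable frequencies.
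\end{abstract}

\maketitle

\section{Introduction}

\subsection{Infinite sum-product configurations}

For a subset $B$ of a commutative ring, write
\[
B\oplus B=\{b+c: b,c\in B,\ b\neq c\},\qquad B\odot B=\{bc: b,c\in B,\ b\neq c\},
\]
and $\SP(B)=(B\oplus B)\cup(B\odot B)$. By Ramsey's theorem, a finite coloring of $\N$ admits an infinite set $B$ with $B\oplus B$ monochromatic, and the same holds for $B\odot B$.

Finite patterns that mix the two operations are by now well understood. Green and Sanders \cite{gs} found monochromatic quadruples $\{x,y,x+y,xy\}$ in large prime fields, and Moreira \cite{moreira} found $\{x,x+y,xy\}$ in $\N$. Bowen and Sabok \cite{bs} and Alweiss \cite{alweiss} treated $\Q$, and a recent preprint \cite{openai} proves Hindman's conjecture on finite sums and products in $\N$. For infinite sets the situation in $\N$ is the opposite.

\begin{theorem}[Hindman \cite{hindman}]\label{thm: hindman}
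There is a finite coloring of $\N$ such that $\SP(B)$ is not monochromatic for any infinite $B\subseteq\N$.
\end{theorem}

Shorter proofs appear in \cite{hil,witness}. Other infinite sum-product configurations are studied in \cite{griffin}. For related problems see the survey \cite{kmrr_survey}, two of whose sum-product questions are answered negatively in \cite{ls}.

\subsection{Pairwise sums and products in fields}

Hindman, Ivan, and Leader \cite{hil} draw attention to the problem of what becomes of Theorem \ref{thm: hindman} in larger structures, above all in $\Q$ and $\R$. We consider it in the following form.

\begin{question}\label{q: main}
Let $K$ be an infinite field and $r\ge2$. Does every $r$-coloring of $K$ admit an infinite set $B\subseteq K$ with $\SP(B)$ monochromatic?
\end{question}

Bergelson, Hindman, and Leader \cite{bhl} proved a much stronger conclusion for \emph{measurable} colorings of $\R$. For arbitrary colorings, the results in \cite{hil} are obstructions. One coloring of the positive reals rules out every $B$ that is bounded and bounded away from zero. One coloring of the positive rationals rules out every bounded $B$ whose denominators involve only finitely many primes. To our knowledge, no positive answer to Question \ref{q: main} was known for any $K$ and any $r\geq2$.

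Our starting point is a paper of Ackelsberg \cite{ackelsberg}, which shows that the pattern $\{b_i,\,b_i^2+b_j:i<j\}$ is partition regular over $\Q$ although it is not over $\N$. His idea is that polynomial phases on a field have no local bias. The averages that govern the pattern are controlled by an Abramov factor, and there they can be computed exactly. The outcome is a \emph{progressive} measure in the sense of Kra, Moreira, Richter, and Robertson \cite{kmrr2,kmrr_FS}, from which an infinite set can be extracted. This idea applies to sums and products because of the identity
\begin{equation}\label{eq: square}
(b+c)^2=b^2+c^2+2bc,
\end{equation}
through which a quadratic phase of the sum interacts with a linear phase of the product.

\subsection{New results}

The first theorem answers Question \ref{q: main} for two colors over $\Q$ and $\R$.

\begin{theorem}\label{thm: two}
Let $K$ be an infinite field of characteristic different from $2$. For every $2$-coloring of $K$, there is an infinite set $B\subseteq K$ such that $\SP(B)$ is monochromatic.
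\end{theorem}

The theorem also holds for the positive rationals. Extend the coloring so that $x$ and $-x$ have the same color, pass to an infinite subset of $B$ of constant sign, and replace $B$ by $-B$ if necessary.

A set $A\subseteq K$ is \emph{syndetic} if finitely many additive translates of $A$ cover $K$.

\begin{theorem}\label{thm: syndetic}
Let $K$ be a countably infinite field of characteristic different from $2$. Every syndetic subset of $K$ contains $\SP(B)$ for some infinite set $B\subseteq K$.
\end{theorem}

The odd numbers show that this fails in $\N$, and the complement of an additive subgroup of index $2$ shows that it fails in characteristic $2$.

For fields such as $\overline{\F}_p$, we answer Question \ref{q: main} completely.

\begin{theorem}\label{thm: finite}
Let $K$ be an infinite algebraic extension of a finite field. For every finite coloring of $K$, there is an infinite set $B\subseteq K$ such that $\SP(B)$ is monochromatic.
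\end{theorem}

Finally, we prove a density theorem in the spirit of the $B+B+t$ theorem of \cite{kmrr2}, with a dilation in place of the shift. An \emph{invariant mean} on $K$ is a positive linear functional $m$ on $\ell^\infty(K)$ with $m(1)=1$ that is invariant under all affine maps $x\mapsto sx+t$, $s\neq0$. Such means exist because the affine group is solvable.

\begin{theorem}\label{thm: density}
Let $K$ be a countably infinite field of characteristic different from $2$ in which the nonzero squares have finite index in $K^\times$. If $A\subseteq K$ and $m(\ind_A)>0$ for some invariant mean $m$, then $s\cdot\SP(B)\subseteq A$ for some $s\in K^\times$ and some infinite set $B\subseteq K$.
\end{theorem}

Taking $K$ to be the real algebraic numbers, we see that every finite coloring of $\R$ has a monochromatic set $s\cdot\SP(B)$ with $s\ne0$ and $B$ infinite. The set of negative numbers shows that $s$ cannot be omitted from Theorem \ref{thm: density}.

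We do not settle Question \ref{q: main} for $\Q$ or $\R$ when $r\ge3$. Section \ref{sec: questions} explains where the method stops.

\subsection{Overview of the paper}

Section \ref{sec: dynamics} reduces all four theorems to finding a nonzero \emph{progressive function}. The use of the affine group follows Bergelson and Moreira \cite{bm}. Section \ref{sec: characteristic} shows that the relevant correlations are spanned by products of quadratic phases and multiplicative characters. This is an ergodic counterpart of a finite-field theorem of Green and Sanders \cite[Section 2]{gs}, and we use their Cauchy--Schwarz argument. Related double averages were studied by Kousek \cite{kousek}. In our setting the translations need not act ergodically, so frequencies may vary from point to point. The Wiener--Wintner-type theorem that deals with this is proved in Section \ref{sec: ww}.

In Section \ref{sec: progressive} we construct a progressive function and compute its integral. Sections \ref{sec: two}--\ref{sec: density} use this formula to prove the main theorems.

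\section{Dynamical reformulation of the main theorems}\label{sec: dynamics}

Every infinite field has a countably infinite subfield. So from now on $K$ is countably infinite, and we assume that $K$ is perfect if it has characteristic $2$. Fix an invariant mean $m$, and write $m_b\,u(b)$ for $m(u)$. Finite sets have mean zero, so $u$ only needs to be defined outside a finite set.

Let $X=\beta K$, with the $\sigma$-algebra generated by the clopen sets. We identify subsets of $K$ with their closures and bounded functions on $K$ with their continuous extensions. There is a probability measure $\mu$ on $X$ with $\int u\,d\mu=m(u)$ for $u\in\ell^\infty(K)$. The affine maps extend to $\mu$-preserving homeomorphisms, which we still write as $x\mapsto sx+t$.

Put $T_bf(x)=f(x+b)$ and $\Delta_bf=T_bf\cdot\overline f$. Let $\mI$ be the $\sigma$-algebra of sets that are translation-invariant modulo $\mu$. Dilations preserve $\mI$, so they commute with $\E{\cdot}{\mI}$.

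For $u\in\ell^\infty(K)$ and $v,f,g\in L^\infty(\mu)$, define
\[
C_{v,f,g}(b)=\int v(x)f(x+b)g(bx)\,d\mu(x),\qquad \Lambda(u,v,f,g)=m_b\,u(b)C_{v,f,g}(b).
\]
The iterated functional $m_b\int\cdot\,d\mu(x)$ is positive, so it obeys the Cauchy--Schwarz inequality. It is unchanged by an affine substitution in $b$ or in $x$. We exchange the order of $m$ and $\int$ only for finite sums of functions of the form $u(b)v(x)$.

The next notion plays the role of the progressive measures in \cite{kmrr_FS,ackelsberg}.

\begin{definition}
Let $A,A'\subseteq K$. A measurable function $D:X\to[0,1]$ is \emph{progressive for $(A,A')$} if for every $S\subseteq K$,
\[
\int\ind_SD\,d\mu>0\quad\Longrightarrow\quad\Lambda(\ind_S,\ind_SD,\ind_A,\ind_{A'})>0.
\]
\end{definition}

\begin{proposition}\label{prop: extract}
If $D$ is progressive for $(A,A')$ and $\int D\,d\mu>0$, then there is an infinite set $B\subseteq K$ with $B\oplus B\subseteq A$ and $B\odot B\subseteq A'$.
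\end{proposition}

\begin{proof}
Let $S_1=K^\times$. Suppose that $\int\ind_{S_n}D\,d\mu>0$. Since $D$ is progressive, there is $b_n\in S_n$ such that the set
\[
S_{n+1}=\big(S_n\cap(A-b_n)\cap b_n^{-1}A'\big)\setminus\{b_n\}
\]
satisfies $\int\ind_{S_{n+1}}D\,d\mu>0$. If $i<j$, then $b_j\in S_{i+1}$. Hence $b_j\neq b_i$, $b_i+b_j\in A$, and $b_ib_j\in A'$.
\end{proof}

\section{Characteristic factors for sum-product averages}\label{sec: characteristic}

\subsection{Spectral preliminaries}

Let $\Gamma$ be either $(K,+)$ or $K^\times$, so that $m$ is an invariant mean on $\Gamma$. Let $\sigma$ be a finite complex measure on $\hat\Gamma$, and put $\hat\sigma(b)=\int\gamma(b)\,d\sigma(\gamma)$. By dominated convergence, the averages of $\hat\sigma$ over translates of F{\o}lner sets converge to the mass of $\sigma$ at the trivial character, uniformly in the translate. This mass therefore equals $m(\hat\sigma)$. Wiener's formula follows as usual:
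\begin{equation}\label{eq: wiener}
m\big(|\hat\sigma|^2\big)=\sum_{\gamma\in\hat\Gamma}|\sigma(\{\gamma\})|^2.
\end{equation}
By the spectral theorem, we obtain two facts about any unitary representation $U$ of $\Gamma$. First, $m_b\ip{U_b\varphi}{\psi}=\ip{P\varphi}{\psi}$, where $P$ is the projection onto the invariant vectors. Second, the function $b\mapsto\ip{U_b\varphi}{\psi}$ lies in the closed span in $L^2(\mu)$ of the characters of $\Gamma$.

We write the dual $\hat K$ of $(K,+)$ additively. It is a vector space over $K$, with $(s\xi)(b)=\xi(sb)$. Put $e(\xi)=\xi(1)$ and $e_\xi(b)=e(b\xi)$. The projection onto $\{\varphi: T_b\varphi=e(b\xi)\varphi\text{ for all }b\}$ is $P_\xi\varphi=e_\xi\cdot\E{\varphi\,\overline{e_\xi}}{\mI}$, and we have
\begin{equation}\label{eq: eigen}
m_b\,e(-b\xi)\ip{T_b\varphi}{\psi}=\ip{P_\xi\varphi}{\psi},\qquad
m_b\,|\ip{T_b\varphi}{\psi}|^2=\sum_{\xi}|\ip{P_\xi\varphi}{P_\xi\psi}|^2.
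\end{equation}
The letter $\chi$ always denotes a character of $K^\times$.

\subsection{Two van der Corput lemmas}

Let $w:K\to L^2(\mu)$ and $\psi\in L^2(\mu)$ be bounded in norm by $1$, and let $H\subseteq K$ be finite. Averaging over the substitutions $b\mapsto b+h$ for $h\in H$ and applying Cauchy--Schwarz gives
\begin{equation}\label{eq: vdc}
|m_b\ip{w(b)}{\psi}|^2\le\frac1{|H|}+\sum_{d\in(H-H)\setminus\{0\}}|m_b\ip{w(b+d)}{w(b)}|.
\end{equation}
The second lemma uses substitutions that fix the product $bx$.

\begin{lemma}\label{lem: mult vdc}
Let $u\in\ell^\infty(K)$ and $v,f\in L^\infty(\mu)$. For $z\in K^\times$, let
\[
J(z)=m_b\int u(zb)\overline{u(b)}\;v(x/z)\overline{v(x)}\;f(x/z+zb)\overline{f(x+b)}\,d\mu(x).
\]
If $m(|J|)=0$, then $\Lambda(u,v,f,g)=0$ for every $g\in L^\infty(\mu)$.
\end{lemma}

\begin{proof}
Assume that all four functions are bounded by $1$. For each $s\in K^\times$, the substitution $(b,x)\mapsto(sb,x/s)$ gives
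\[
\Lambda(u,v,f,g)=m_b\int g(bx)\,u(sb)v(x/s)f(x/s+sb)\,d\mu(x).
\]
Averaging over $s_1,\dots,s_n$ and applying Cauchy--Schwarz, we get
\[
|\Lambda(u,v,f,g)|^2\le n^{-2}\sum_{i,j}J(s_j/s_i).
\]
For $\eps>0$, the set $\{|J|>\eps\}$ and all of its dilates have mean zero. So we can choose the $s_j$ one at a time with $|J(s_j/s_i)|\le\eps$ for $i<j$. Since $J(1/z)=\overline{J(z)}$, the right-hand side is then at most $1/n+\eps$.
\end{proof}

\subsection{Quadratic phases}

A \emph{quadratic phase} is a function $q:K\to\mathbb S^1$ such that, for some $\eta=\eta_q\in\hat K$,
\begin{equation}\label{eq: quadratic}
q(x+y)=q(x)q(y)e_\eta(xy)\qquad(x,y\in K).
\end{equation}
This is the abstract form of \eqref{eq: square}. The quadratic phases form a group $\mQ$, and those with $\eta_q=0$ are the additive characters. Every $\eta$ occurs. If the characteristic is not $2$, take $q(x)=e_\eta(x^2/2)$. In general, $e_\eta(xy)$ is a symmetric $2$-cocycle with values in a divisible group, and hence is a coboundary.

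\begin{lemma}\label{lem: weyl}
Let $q\in\mQ$ and $\chi\in\hat{K^\times}$.
\begin{enumerate}[(a)]
\item If $\eta_q\ne0$, then $m_b\,q(b)\ip{T_b\varphi}{\psi}=0$ for all $\varphi,\psi\in L^2(\mu)$.
\item $m(q\chi)=0$ unless $q=1$ and $\chi=1$.
\item If $q^2=1$, then $\eta_q=0$. If in addition the characteristic is not $2$, then $q=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $w(b)=q(b)T_b\varphi$. For $d\neq0$, the inner product $\ip{w(b+d)}{w(b)}$ is a constant multiple of the nontrivial character $b\mapsto e(bd\eta_q)$. Now apply \eqref{eq: vdc}.

(b) The case $q=1$ follows from dilation invariance. Suppose that $q\ne1$ and $s'\ne\pm s$. The quadratic phase $b\mapsto q(sb)\overline{q(s'b)}$ has parameter $(s^2-s'^2)\eta_q$, and it is a nontrivial additive character if $\eta_q=0$. In either case it has mean zero, using (a) with $\varphi=\psi=1$. So infinitely many dilates of $q\chi$ are pairwise orthogonal. They all have the same mean, which must be $0$ by Bessel's inequality.

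(c) If the characteristic is not $2$, then $\hat K$ has no element of order $2$. Since $2\eta_q=0$, we get $\eta_q=0$, and then $q=1$. In characteristic $2$, taking $x=y$ in \eqref{eq: quadratic} gives $e_{\eta_q}(x^2)=1$, and every element of $K$ is a square.
\end{proof}

Let $G=G_+\times G_\times$ be the compact dual of the discrete group $\mQ\times\hat{K^\times}$. Evaluation defines a map $\iota:K^\times\to G$, which extends continuously to $X\setminus\{0\}$. By Lemma \ref{lem: weyl}(b), $\iota$ sends $\mu$ to Haar measure. Let $\mZ\subseteq L^2(\mu)$ be the closed span of the functions $q\chi$. This is the $L^2$ space of the $\sigma$-algebra that they generate.

\subsection{The Abramov factor is characteristic for the sum}

Following \cite{fh}, we call $\varphi\in L^\infty(\mu)$ a \emph{generalized eigenfunction} if there is an $\mI$-measurable map $\alpha:X\to\hat K$ such that $T_b\varphi=e(b\alpha)\varphi$ for all $b\in K$. Consider the products $q\varphi$, where $q\in\mQ$ and $\varphi$ is a generalized eigenfunction. They are closed under multiplication and conjugation, so they span a dense subspace of $L^2(\mA)$ for some $\sigma$-algebra $\mA$. This is the version of the order $2$ Abramov factor that we need.

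\begin{lemma}\label{lem: U2}
If $f\in L^\infty(\mu)$ is orthogonal to all generalized eigenfunctions, then $m_h\|\E{\Delta_hf}{\mI}\|_2^2=0$.
\end{lemma}

\begin{proof}
By Bochner's theorem, there is an $\mI$-measurable family of positive measures $\sigma_x$ on $\hat K$ with $\hat{\sigma_x}(h)=\E{\Delta_hf}{\mI}(x)$. The function $h\mapsto\int|\hat{\sigma_x}(h)|^2\,d\mu$ is the Fourier transform of a measure whose mass at $0$ is $\int\sum_\xi\sigma_x(\{\xi\})^2\,d\mu$. So it suffices to show that almost every $\sigma_x$ has no atoms.

Let $\alpha(x)$ be an atom of $\sigma_x$ of largest mass, with ties broken by a fixed Borel linear order, and let $\alpha(x)=0$ if there is no atom. Then $\alpha$ is $\mI$-measurable, so $U_b=e(-b\alpha)T_b$ is a unitary representation of $(K,+)$. The F{\o}lner averages of $U_bf$ converge to a bounded $U$-invariant function $\varphi$, which is a generalized eigenfunction. By dominated convergence, $0=\ip{\varphi}{f}=\int\sigma_x(\{\alpha(x)\})\,d\mu$.
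\end{proof}

The next proof follows \cite[Section 2]{gs}, with spectral measures in place of Fourier coefficients.

\begin{proposition}\label{prop: abramov}
If $f\in L^\infty(\mu)$ and $\E{f}{\mA}=0$, then $\Lambda(u,v,f,g)=0$ for all $u,v,g$.
\end{proposition}

\begin{proof}
Assume that all functions are bounded by $1$. We check the hypothesis of Lemma \ref{lem: mult vdc}. Fix $z\in K^\times$ with $z^2\ne1$, and let
\[
w(b)(x)=u(zb)\overline{u(b)}f(x/z+zb)\overline{f(x+b)}.
\]
For $d\neq0$, put $R(x)=(\Delta_{zd}f)(x/z)$. The substitution $x\mapsto x-b$ shows that
\[
|\ip{w(b+d)}{w(b)}|\le|\ip{T_{(z^2-1)b}R}{\Delta_df}|.
\]
We have $\|P_\xi R\|_2=\|P_{z\xi}\Delta_{zd}f\|_2$. So by \eqref{eq: eigen}, the mean square in $b$ of the right-hand side is at most
\[
N_d(z)=\sum_\xi\|P_\xi\Delta_df\|_2^2\,\|P_{z\xi}\Delta_{zd}f\|_2^2.
\]
Thus \eqref{eq: vdc} gives $|J(z)|^2\le|H|^{-1}+\sum_{d\in(H-H)\setminus\{0\}}N_d(z)^{1/2}$ for every finite $H\subseteq K$. It remains to prove that $m(N_d)=0$ for each $d\ne0$.

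The series defining $N_d$ converges uniformly in $z$, so we may consider a single $\xi$. Choose $q\in\mQ$ with $\eta_q=\xi/d$. Then $\Delta_{zd}q=q(zd)e_{z\xi}$, and hence
\[
\|P_{z\xi}\Delta_{zd}f\|_2=\|\E{\Delta_{zd}(f\overline q)}{\mI}\|_2.
\]
The function $f\overline q$ is orthogonal to all generalized eigenfunctions. By Lemma \ref{lem: U2}, the last expression has mean square zero in $z$.
\end{proof}

\subsection{A structure theorem for correlations}

The following result is proved in Section \ref{sec: ww}.

\begin{theorem}\label{thm: ww}
Let $\alpha:X\to\hat K$ be measurable, and let $V,g\in L^\infty(\mu)$. Then the function
\[
c(b)=\int V(x)\,e(b\alpha(x))\,g(bx)\,d\mu(x)
\]
lies in the closed span in $L^2(\mu)$ of the functions $e_\xi\chi$, where $\xi\in\hat K$ and $\chi\in\hat{K^\times}$.
\end{theorem}

\begin{theorem}\label{thm: structure}
For all $v,f,g\in L^\infty(\mu)$, we have $C_{v,f,g}\in\mZ$.
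\end{theorem}

\begin{proof}
If $\E{f}{\mA}=0$, then Proposition \ref{prop: abramov} with $u=\overline{C_{v,f,g}}$ shows that $C_{v,f,g}=0$ in $L^2(\mu)$. So we may assume that $f$ is $\mA$-measurable. Since $\sup_b|C_{v,f,g}(b)|\le\|v\|_\infty\|f\|_1\|g\|_\infty$, we may further assume that $f=q\varphi$, where $q\in\mQ$ and $T_b\varphi=e(b\alpha)\varphi$. By \eqref{eq: quadratic},
\[
C_{v,f,g}(b)=q(b)\int(vq\varphi)(x)\,e(b\alpha(x))\,(g\,e_{\eta_q})(bx)\,d\mu(x).
\]
This belongs to $\mZ$ by Theorem \ref{thm: ww}.
\end{proof}

\section{Progressive functions}\label{sec: progressive}

The elements of $B$ all come from one set, so we want $b$ and $x$ to lie in the same place in $G$. We arrange this with an approximate identity.

A \emph{kernel} on a compact abelian group is a nonnegative trigonometric polynomial with integral $1$. There are kernels with almost all of their mass in any given neighborhood $U$ of the identity: approximate $\ind_U$ in $L^2$ by a trigonometric polynomial, take its squared modulus, and normalize. So we may fix ultrafilters on the sets of kernels $\rho_+$ on $G_+$ and $\rho_\times$ on $G_\times$, along which the kernels converge weak$^*$ to the point mass at the identity. Put $\rho=\rho_+\otimes\rho_\times$, and let $\lim_\rho$ denote the iterated limit $\lim_{\rho_\times}\lim_{\rho_+}$. Write
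\[
\rho(b,x)=\rho\big(\iota(b)\iota(x)^{-1}\big)=\sum_{q,\chi}\hat{\rho_+}(q)\,\hat{\rho_\times}(\chi)\,(q\chi)(b)\,\overline{(q\chi)(x)},
\]
and similarly $\rho_\times(b,x)=\sum_\chi\hat{\rho_\times}(\chi)\chi(b)\overline{\chi(x)}$. By Lemma \ref{lem: weyl}(b), these functions have average $1$ in each variable.

Given $A,A'\subseteq K$, we can therefore define a function $D_\rho$ with $0\le D_\rho\le1$ by
\begin{equation}\label{eq: D}
\int vD_\rho\,d\mu=m_b\int\rho(b,x)\,v(x)\,\ind_A(x+b)\,\ind_{A'}(bx)\,d\mu(x)\qquad(v\in L^1(\mu)).
\end{equation}
Let $D_{A,A'}=\lim_\rho D_\rho$, where the limit is taken in the weak$^*$ topology of $L^\infty(\mu)$.

\begin{theorem}\label{thm: progressive}
The function $D=D_{A,A'}$ is progressive for $(A,A')$.
\end{theorem}

\begin{proof}
Let $S\subseteq K$ and $v=\ind_SD$. Suppose that $\Lambda(\ind_S,v,\ind_A,\ind_{A'})=0$. We must show that $v=0$. Let
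\[
C_\rho(b)=\int\rho(b,x)\,v(x)\,\ind_A(x+b)\,\ind_{A'}(bx)\,d\mu(x).
\]
Then $0\le C_\rho\le1$. Since $\rho$ is bounded, our assumption gives $m(\ind_SC_\rho)=0$. Expanding $\rho$ and applying Theorem \ref{thm: structure} to each term, we see that $C_\rho\in\mZ$. Hence $\int\theta C_\rho\,d\mu=0$, where $\theta$ is the projection of $\ind_S$ to $\mZ$.

Given $\eps>0$, choose $\theta'\in C(G)$ with $\|\theta-\theta'\circ\iota\|_1<\eps$. Then
\[
|m_b\,\theta'(\iota(b))C_\rho(b)|\le\eps
\]
for every $\rho$. Let $\omega(t)=\sup_{y\in G}|\theta'(ty)-\theta'(y)|$, which is continuous and vanishes at the identity. By \eqref{eq: D},
\[
\Big|m_b\,\theta'(\iota(b))C_\rho(b)-\int(\theta'\circ\iota)\,vD_\rho\,d\mu\Big|\le\int_G\rho\,\omega,
\]
and the right-hand side tends to $0$. Therefore $|\int(\theta'\circ\iota)\,vD\,d\mu|\le\eps$, and so $\int\theta\,\ind_SD^2\,d\mu\le2\eps$.

Since $\eps$ is arbitrary, $\theta\,\ind_SD^2=0$ almost everywhere. But $\theta$ is a conditional expectation of $\ind_S$, so it is positive almost everywhere on $S$. Thus $v=0$.
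\end{proof}

It remains to decide when $D_{A,A'}$ is nonzero. The next lemma expresses the absence of local obstructions in a field.

\begin{lemma}\label{lem: vanishing}
Let $q\in\mQ$, $\chi,\chi'\in\hat{K^\times}$, and $f,g\in L^\infty(\mu)$. If $q\ne1$ or $\E{f}{\mI}=0$, then $\Lambda(q\chi,\chi',f,g)=0$.
\end{lemma}

\begin{proof}
Let $f_z(x)=f(x/z)$. In the notation of Lemma \ref{lem: mult vdc},
\[
|J(z)|=\big|m_b\,q(zb)\overline{q(b)}\,\ip{T_{(z^2-1)b}f_z}{f}\big|.
\]
Suppose that $z^2\ne1$. If $\eta_q\ne0$, then $J(z)=0$ by Lemma \ref{lem: weyl}(a). If $q=e_\xi$, then \eqref{eq: eigen} gives $|J(z)|\le\|f\|_2\,\|P_{-\xi/(z+1)}f\|_2$. For $\xi\ne0$, the frequencies $-\xi/(z+1)$ are distinct, so $\sum_z|J(z)|^2<\infty$. For $\xi=0$, we have $P_0f=\E{f}{\mI}=0$. In all cases $m(|J|)=0$.
\end{proof}

Put $\rho_0=\sum_{q^2=1}\hat{\rho_+}(q)\,\overline q$. This function is nonnegative, since it is obtained by averaging $\rho_+$ over the cosets of a closed subgroup. By Lemma \ref{lem: weyl}(c), it is a combination of additive characters, and $\rho_0=1$ unless the characteristic is $2$.

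\begin{theorem}\label{thm: mass}
For every $\rho$,
\[
\int D_\rho\,d\mu=m_b\int\rho_\times(b,x)\,\E{\rho_0\ind_A}{\mI}(x)\,\ind_{A'}(bx)\,d\mu(x).
\]
\end{theorem}

\begin{proof}
Take $v=1$ in \eqref{eq: D} and expand $\rho$. By \eqref{eq: quadratic},
\[
q(b)\overline{q(x)}=q(b)^2\,\overline{q(x+b)}\,e_{\eta_q}(bx).
\]
So the term with coefficient $\hat{\rho_+}(q)\hat{\rho_\times}(\chi)$ is $\Lambda(q^2\chi,\overline\chi,\overline q\,\ind_A,e_{\eta_q}\ind_{A'})$. By Lemma \ref{lem: vanishing}, this is zero unless $q^2=1$. In that case $\eta_q=0$, and the same lemma allows us to replace $\overline q\,\ind_A$ by the translation-invariant function $\E{\overline q\,\ind_A}{\mI}$. Summing over $q$ and $\chi$ gives the formula.
\end{proof}

\section{Proofs of Theorems \ref{thm: two} and \ref{thm: syndetic}}\label{sec: two}

In this section the characteristic is not $2$, so $\rho_0=1$.

\subsection{Two colors}

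We distinguish a case in which the colors are interspersed from a case in which they are not. A similar dichotomy is used for finite patterns in \cite{bowen}.

\begin{proof}[Proof of Theorem \ref{thm: two}]
Let $A_1,A_2$ be the color classes, let $m$ be any invariant mean, and put $F_k=\E{\ind_{A_k}}{\mI}$. Since $\ind_{A_1}+\ind_{A_2}=1$, Theorem \ref{thm: mass} gives
\begin{align*}
\sum_{k=1}^2\int D_{A_k,A_k}\,d\mu&=\lim_\rho m_b\int\rho_\times(b,x)\sum_{k=1}^2F_k(x)\ind_{A_k}(bx)\,d\mu(x)\\
&\ge\int\min(F_1,F_2)\,d\mu.
\end{align*}
If the last integral is positive, we are done by Theorem \ref{thm: progressive} and Proposition \ref{prop: extract}.

Otherwise $F_k$ takes only the values $0$ and $1$, so $F_k=\ind_{A_k}$ almost everywhere. Then $A_k\triangle(A_k-h)$ has mean zero for every $h\in K$. We finish with the Galvin--Glazer argument. The support of $\mu$ is closed and dilation-invariant, so it is a compact left ideal of the semigroup $(\beta K^\times,\cdot)$. It contains an idempotent ultrafilter $p$ by the Ellis--Numakura lemma \cite[Theorem 2.5]{hs}. No set of mean zero belongs to $p$.

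Let $A$ be the color class in $p$. Then $A-h\in p$ for all $h\in K$. Since $p\cdot p=p$, the set $A^*=\{b\in K^\times:b^{-1}A\in p\}$ also belongs to $p$. So we can choose distinct elements $b_1,b_2,\ldots$ with
\[
b_n\in A^*\cap\bigcap_{i<n}\big((A-b_i)\cap b_i^{-1}A\big).
\]
The set $B=\{b_n:n\in\N\}$ satisfies $\SP(B)\subseteq A$.
\end{proof}

\subsection{Syndetic sets}

Here the mean must be chosen with more care.

\begin{lemma}\label{lem: special mean}
There is an invariant mean for which every $\chi\in\hat{K^\times}$ is $\mI$-measurable.
\end{lemma}

\begin{proof}
Let $\Xi$ be the set of $x\in X\setminus K$ such that $\chi(x+h)=\chi(x)$ for all $\chi$ and all $h\in K$. It is closed and invariant under affine maps. If it is nonempty, then it carries an invariant probability measure by amenability, and this measure gives the required mean.

Fix characters $\chi_1,\dots,\chi_n$, a finite set $H\ni0$, and $\eps>0$. By compactness, it suffices to find infinitely many $x\in K$ with $|\chi_i(x+h)-\chi_i(x)|<\eps$ for all $i$ and all $h\in H$. Finitely color $K^\times$ so that each $\chi_i$ varies by less than $\eps$ on each class, and give $0$ its own color.

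Let $H_1\subseteq K$ be finite with $|H_1|\ge2$. There are $y\in K$ and $d\in K^\times$ such that $y+d(H_1+H)$ is monochromatic. Indeed, take $t_1,\dots,t_N\in K$ with no vanishing nonempty subsum, color each word $w\in(H_1+H)^N$ by the color of $\sum_iw_it_i$, and apply the Hales--Jewett theorem \cite{hj}. Every $x\in y/d+H_1$ has the desired property, and $|H_1|$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: syndetic}]
Use the mean from Lemma \ref{lem: special mean}. If $n$ translates of $A$ cover $K$, then $F=\E{\ind_A}{\mI}\ge1/n$. For fixed $b$, the function $\rho_\times(b,\cdot)F$ is $\mI$-measurable. So in Theorem \ref{thm: mass} we may replace $\ind_A(bx)$ by $F(bx)$, and we obtain
\[
\int D_{A,A}\,d\mu=\lim_\rho m_b\int\rho_\times(b,x)F(x)F(bx)\,d\mu(x)\ge n^{-2}.
\]
Now apply Theorem \ref{thm: progressive} and Proposition \ref{prop: extract}.
\end{proof}

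\section{Proof of Theorem \ref{thm: finite}}\label{sec: finite}

Write $K$ as an increasing union of finite subfields $K_n$. Let $m$ be the limit of the averages over $K_n$ along a nonprincipal ultrafilter on $\N$. This is an invariant mean. The field $K$ is perfect, and the product of two nonsquares is a square. So at most two characters $\chi$ satisfy $\chi^2=1$.

For this mean, the multiplicative characters behave in the opposite way to Lemma \ref{lem: special mean}.

\begin{lemma}\label{lem: independent}
We have $\E{e_\xi\chi}{\mI}=0$ unless $\xi=0$ and $\chi=1$.
\end{lemma}

\begin{proof}
This is clear if $\chi=1$. Let $\chi\ne1$ and $h\ne0$. For large $n$, the map $x\mapsto1+h/x$ is a bijection from $K_n^\times$ to $K_n\setminus\{1\}$, and $\chi$ is nontrivial on $K_n^\times$. Hence
\[
\ip{T_h(e_\xi\chi)}{e_\xi\chi}=e(h\xi)\,m_x\,\chi(1+h/x)=0.
\]
The translates of $e_\xi\chi$ are thus orthonormal, so their F{\o}lner averages tend to $0$.
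\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: finite}]
Let $A_1,\dots,A_r$ be the color classes. Let $\mJ$ be the $\sigma$-algebra generated by $\mI$ and the characters $\chi$. It is preserved by dilations. By Lemma \ref{lem: independent}, every nontrivial additive character is orthogonal to $L^2(\mJ)$, so $\E{\rho_0}{\mJ}=1$. Define
\[
H_k=\E{\ind_{A_k}}{\mJ},\qquad H_k'=\lim_{\rho_+}\E{\rho_0\ind_{A_k}}{\mJ},\qquad F_k=\E{H_k'}{\mI},
\]
where the limit is weak$^*$. (In odd characteristic, $H_k'=H_k$.) Then $H_k'\ge0$ and $\sum_kH_k'=1$. Moreover, $H_k'$ vanishes almost everywhere on $\{H_k=0\}$ and on $\{F_k=0\}$. So for almost every $x$ there is a color $k$ with $F_k(x)>0$ and $H_k(x)>0$. Choose $\delta>0$ so small that the set
\[
N=\{x:\min(F_k(x),H_k(x))<\delta\text{ for all }k\}
\]
has measure at most $2^{-r-2}$.

For fixed $\rho_\times$, the functional $F\mapsto m_b\int\rho_\times(b,x)F(x)\ind_{A_k}(bx)\,d\mu$ is bounded on $L^1(\mu)$, and hence is weak$^*$ continuous on $L^\infty(\mu)$. So we may take the limit over $\rho_+$ in Theorem \ref{thm: mass}. Since $\rho_\times(b,\cdot)F_k$ is $\mJ$-measurable, this gives
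\begin{equation}\label{eq: total}
\sum_k\int D_{A_k,A_k}\,d\mu=\lim_{\rho_\times}m_b\int\rho_\times(b,x)\sum_kF_k(x)H_k(bx)\,d\mu(x).
\end{equation}

For $L\subseteq\{1,\dots,r\}$, let $E_L\in\mI$ be the set of $x$ with $\{k:F_k(x)\ge\delta\}=L$. If $x$ and $bx$ lie in the same set $E_L$ and $bx\notin N$, then $F_k(x)\geq\delta$ and $H_k(bx)\ge\delta$ for some $k$. Thus
\[
\sum_kF_k(x)H_k(bx)\ge\delta^2\Big(\sum_L\ind_{E_L}(x)\ind_{E_L}(bx)-\ind_N(bx)\Big).
\]
By Lemma \ref{lem: independent}, $\E{\rho_\times(b,\cdot)}{\mI}=1$. So the sum over $L$ contributes
\[
\sum_Lm_b\,\mu(E_L\cap b^{-1}E_L)\ge\sum_L\mu(E_L)^2\ge2^{-r}.
\]
For the remaining term, the substitution $x\mapsto x/b$ gives
\[
m_b\int\rho_\times(b,x)\ind_N(bx)\,d\mu(x)=\sum_\chi\hat{\rho_\times}(\chi)\,m(\chi^2)\int_N\overline\chi\,d\mu\le2\mu(N)\le2^{-r-1}.
\]
Therefore \eqref{eq: total} is at least $\delta^22^{-r-1}$. Some $D_{A_k,A_k}$ is nonzero, and we conclude by Theorem \ref{thm: progressive} and Proposition \ref{prop: extract}.
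\end{proof}

\section{Proof of Theorem \ref{thm: density}}\label{sec: density}

Let $F=\E{\ind_A}{\mI}$. Let $Q_\chi$ be the projection onto the functions $\varphi\in L^2(\mu)$ with $\varphi(bx)=\chi(b)\varphi(x)$ for all $b\in K^\times$. For $s\in K^\times$, Theorem \ref{thm: mass} gives
\[
\int D_{A,s^{-1}A}\,d\mu=\lim_{\rho_\times}\sum_\chi\hat{\rho_\times}(\chi)\,\overline{\chi(s)}\,c_\chi,\qquad c_\chi=\ip{Q_{\overline\chi}\ind_A}{\chi F}.
\]
We have $|c_\chi|\le\|Q_{\overline\chi}\ind_A\|_2\,\|Q_{\overline\chi^2}F\|_2$. By hypothesis, the map $\chi\mapsto\chi^2$ has finite kernel, so $\sum_\chi|c_\chi|<\infty$ by Cauchy--Schwarz. Also $|\hat{\rho_\times}(\chi)|\le1$ and $\hat{\rho_\times}(\chi)\to1$. Hence the limit equals $\sum_\chi\overline{\chi(s)}c_\chi$, whose mean over $s$ is $c_1$.

As in \cite{bm}, the projections $Q_1$ and $\E{\cdot}{\mI}$ commute, so
\[
c_1=\ip{Q_1\ind_A}{F}=\|Q_1F\|_2^2\ge\mu(A)^2>0.
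\]
Thus $D_{A,s^{-1}A}\ne0$ for some $s$. By Theorem \ref{thm: progressive} and Proposition \ref{prop: extract}, there is an infinite set $B_0$ with $B_0\oplus B_0\subseteq A$ and $s(B_0\odot B_0)\subseteq A$. The set $B=sB_0$ satisfies $s^{-1}\SP(B)\subseteq A$. \qed

\section{A Wiener--Wintner theorem with variable frequencies}\label{sec: ww}

We now prove Theorem \ref{thm: ww}. The typical nontrivial example is $\alpha=a+\alpha_0$, where $a\in\hat K$ is constant and $\alpha_0(sx)=s\alpha_0(x)$ for all $s$. We show that multivalued versions of this example account for all of $c$. The constant $a$ is found by a commutator argument, like those used for approximate subgroups of solvable groups \cite{bg}. We may assume that $|V|,|g|\le1$.

\subsection{An infinite-measure extension}

For $s\in K^\times$, let $\alpha_s(x)=s\alpha(x/s)$. Let $\Sigma$ be a countable $K$-subspace of $\hat K$ that contains every $a$ with $\mu\{\alpha_s-\alpha_{s'}=a\}>0$ for some $s,s'$. The affine group $\mathcal G=\Sigma\rtimes K^\times$ of $\Sigma$ acts on $X\times\hat K$ by
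\[
\tau_a(x,\xi)=(x,\xi+a),\qquad M_s(x,\xi)=(sx,s\xi).
\]
Let $\Gamma$ be the graph of $\alpha$, so that $M_s\Gamma$ is the graph of $\alpha_s$. The set $Y=\mathcal G\Gamma$ is a countable union of graphs. Integrating counting measure on the fibers against $\mu$ defines a $\sigma$-finite $\mathcal G$-invariant measure $\nu$ on $Y$. Regard $V$ as a function on $\Gamma$, and put $\Phi(x,\xi)=g(x)e(\xi)$. Then
\[
c(b)=\int_\Gamma V(y)\,\Phi(M_by)\,d\nu(y).
\]

Let $M^a_s=\tau_aM_s\tau_{-a}$. Call a set $Y_0\subseteq Y$ \emph{centered} if it has finite measure and, for some $a\in\Sigma$, it is invariant under $M^a_s$ for all $s$. If $E\subseteq\Gamma\cap Y_0$, then
\[
\int_EV(y)\Phi(M_by)\,d\nu=e((b-1)a)\int_Y(V\ind_E)(y)\,(\Phi\ind_{Y_0})(M^a_by)\,d\nu.
\]
The last integral is a matrix coefficient of a unitary representation of $K^\times$. So this function of $b$ lies in the required closed span.

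By exhaustion, we can write $\Gamma$ as a disjoint union $\Gamma_0\cup E_1\cup E_2\cup\cdots$, where each $E_n$ lies in a centered set and $\Gamma_0$ meets every centered set in a null set. The contributions of the sets $E_n$ form a uniformly convergent series. So we may assume that $V$ is supported on $\Gamma_0$, and it suffices to prove that $m(|c|^2)=0$.

\subsection{Passing to pairs}

The group $\Sigma$ acts freely on $Y$ and has a measurable fundamental domain $\Omega$. To construct it, enumerate $K^\times=\{s_1,s_2,\dots\}$ and remove from each $M_{s_i}\Gamma$ the $\Sigma$-translates of the earlier graphs. Give $Y/\Sigma\cong\Omega$ the measure $\overline\nu=\nu|_\Omega$. Give the quotient $Z=(Y\times Y)/\Sigma\cong\Omega\times Y$ by the diagonal action the measure $\overline\nu\times\nu$. These measures do not depend on the choice of $\Omega$, so they are preserved by the maps $M_s$.

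Let $W\subseteq Z$ be the image of $\Gamma_0\times\Gamma_0$. It has measure at most $1$, and
\begin{equation}\label{eq: pairs}
\ip{\ind_{M_sW}}{\ind_{M_{s'}W}}=\sum_{a\in\Sigma}\nu(M_s\Gamma_0\cap\tau_aM_{s'}\Gamma_0)^2.
\end{equation}
Let $\zeta\ge0$ be the projection of $\ind_W$ to the $K^\times$-invariant vectors of $L^2(Z)$.

\begin{lemma}\label{lem: zeta bound}
We have $m(|c|^2)^2\le\|\zeta\|_2$.
\end{lemma}

\begin{proof}
For each $s$, the substitution $(b,x)\mapsto(sb,x/s)$ gives
\[
m(|c|^2)=m_b\int g(bx)\,\overline{c(sb)}\,V(x/s)\,e(b\alpha_s(x))\,d\mu(x).
\]
Average over $s$ in a finite set $\Psi\subseteq K^\times$ and apply Cauchy--Schwarz. This gives
\[
m(|c|^2)^2\le|\Psi|^{-2}\sum_{s,s'\in\Psi}m\big(|\hat{\sigma_{s,s'}}|\big),
\]
where $\sigma_{s,s'}$ is the image of $V(x/s)\overline{V(x/s')}\,d\mu(x)$ under $\alpha_s-\alpha_{s'}$. Every atom $a$ of this measure lies in $\Sigma$, and $|\sigma_{s,s'}(\{a\})|\le\nu(M_s\Gamma_0\cap\tau_aM_{s'}\Gamma_0)$. By \eqref{eq: wiener}, \eqref{eq: pairs}, and Cauchy--Schwarz again,
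\[
m(|c|^2)^2\le\Big\||\Psi|^{-1}\sum_{s\in\Psi}\ind_{M_sW}\Big\|_2.
\]
Now let $\Psi$ run through a F{\o}lner sequence in $K^\times$ and apply the mean ergodic theorem.
\end{proof}

\subsection{Finishing the proof}

It remains to show that $\zeta=0$. Suppose not. Regard $\zeta$ as a function on $Y\times Y$ that is invariant under the diagonal action of $\mathcal G$, and put $n_y=\zeta(y,\cdot)$. For almost every $y$, we have $n_y\in L^2(\nu)$ and $n_{\gamma y}=\gamma n_y$ for all $\gamma\in\mathcal G$, where $\gamma n=n\circ\gamma^{-1}$. Moreover, $\int_\Omega\|n_y\|_2^2\,d\nu=\|\zeta\|_2^2<\infty$.

\medskip
\noindent\textbf{Step 1.} \emph{For almost every $y$, we have $\tau_an_y\perp n_y$ for all $a\in\Sigma\setminus\{0\}$.}

The function $w(a)=\int_\Omega\ip{\tau_an_y}{n_y}\,d\nu(y)$ is a matrix coefficient for the action of $\Sigma$ on the second coordinate of $Z\cong\Omega\times\Omega\times\Sigma$. This representation is a multiple of the regular one, so $w$ vanishes at infinity. The invariance of $\zeta$ gives $w(sa)=w(a)$ for all $s\in K^\times$. If $a\neq0$, then $K^\times a$ is infinite, so $w(a)=0$. The integrand is nonnegative and $\Sigma$-invariant, so it vanishes almost everywhere on $Y$.

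\medskip
\noindent\textbf{Step 2.} \emph{There is a set $E\subseteq\Gamma_0$ of positive measure such that the elements of $R=\{\gamma\in\mathcal G:\nu(E\cap\gamma E)>0\}$ commute with one another.}

Since $\ip{\zeta}{\ind_W}=\|\zeta\|_2^2>0$, we have $n_y\ne0$ on a subset of $\Gamma_0$ of positive measure. The map $y\mapsto n_y$ is measurable and essentially separably valued. So there are a set $E\subseteq\Gamma_0$ of positive measure and a vector $n=n_{y_0}\ne0$ satisfying Step 1 such that
\[
\|n_y-n\|_2<\tfrac1{10}\|n\|_2\qquad(y\in E).
\]
Each $\gamma\in R$ then satisfies $\|\gamma n-n\|_2<\frac15\|n\|_2$. The commutator of two elements of $R$ is a translation $\tau_a$ with $\|\tau_an-n\|_2<\frac45\|n\|_2$. By Step 1, $a=0$.

\medskip
\noindent\textbf{Step 3.} \emph{The set $E$ meets a centered set in positive measure.}

The image $\overline E$ of $E$ in $Y/\Sigma$ lies in the set $\{y:\|n_y\|_2>\frac12\|n\|_2\}$, which is $K^\times$-invariant and has finite measure. So $\ind_{\overline E}$ has a nonzero invariant component, and
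\begin{equation}\label{eq: returns}
m_s\sum_{a\in\Sigma}\nu(E\cap\tau_aM_sE)=m_s\,\overline\nu(\overline E\cap M_s\overline E)>0.
\end{equation}
In particular, $R$ contains an element that is not a translation. As an affine map of $\Sigma$, this element has a unique fixed point $a_0$. By Step 2, every element of $R$ fixes $a_0$, and so has the form $M^{a_0}_s$. Hence \eqref{eq: returns} says that $m_s\,\nu(E\cap M_s^{a_0}E)>0$.

Let $\psi\ge0$ be the projection of $\ind_E$ to the vectors of $L^2(\nu)$ that are invariant under all $M_s^{a_0}$. We have shown that $\ip{\psi}{\ind_E}>0$. For small $\eps>0$, the set $\{\psi>\eps\}$ is centered, up to a null set, and meets $E$ in positive measure.

\medskip
Step 3 contradicts the choice of $\Gamma_0$. So $\zeta=0$, and Lemma \ref{lem: zeta bound} completes the proof of Theorem \ref{thm: ww}. \qed

\section{Open questions}\label{sec: questions}

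The main remaining case of Question \ref{q: main} is the following.

\begin{question}
Let $r\ge3$. Does every $r$-coloring of $\Q$, or of $\R$, admit an infinite set $B$ with $\SP(B)$ monochromatic?
\end{question}

By Theorem \ref{thm: syndetic}, no color class of a counterexample on $\Q$ can be syndetic. The proof of Theorem \ref{thm: finite} does not carry over because Lemma \ref{lem: independent} fails over $\Q$. For every invariant mean, the $2$-adic valuation $v_2$ satisfies $v_2(x+b)=v_2(x)$ for almost every $x$, so the characters that factor through $v_2$ are $\mI$-measurable.

To see the effect, color $x$ by the parity of $v_2(v_2(x))$. The kernels $\rho$ force $v_2(b)$ and $v_2(x)$ to be $2$-adically close. Then $x+b$ and $bx$ have opposite colors with probability tending to $1$, so all of the functions $D_{A_k,A_k}$ vanish. For this $2$-coloring the idempotent in Section \ref{sec: two} supplies a set $B$, but that argument is lost once we also color by the parity of $\lfloor x\rfloor$. A solution for more colors may have to combine the two arguments.

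It is also natural to ask for more summands in the fields covered by Theorem \ref{thm: finite}.

\begin{question}
Let $k\ge3$. Does every finite coloring of $\overline{\F}_p$ admit an infinite set $B$ such that all sums and all products of $k$ distinct elements of $B$ have the same color?
\end{question}

\end{document}
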